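\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bareket's inequality in three dimensions]{Bareket's inequality for convex domains\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among convex domains in $\R^3$ of given volume the ball is the unique maximiser of the lowest Robin eigenvalue, for every negative boundary parameter. This settles the three-dimensional case of a conjecture of Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k. The test function is built from suitably shifted distances to the supporting planes of the domain.
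\end{abstract}

\maketitle

{\bf AMS Mathematics Subject Classification:} 35P15, 49Q10, 52A40\\

{\bf Keywords:} Robin Laplacian, Bareket's conjecture, convex domains\\

\section{Introduction}

The Faber--Krahn inequality says that a ball has the smallest first Dirichlet eigenvalue among all domains of the same volume. By the work of M.-H. Bossel \cite{Bo} and D. Daners \cite{Da}, this remains true for Robin conditions with a positive parameter. For a negative parameter $-\beta$ the lowest eigenvalue on a bounded Lipschitz domain $\Omega\subset\R^n$ is
\begin{equation}\label{lambda}
\lambda_\beta(\Omega)=\min_{0\ne u\in H^1(\Omega)}
\frac{\int_\Omega|\nabla u|^2\,dx-\beta\int_{\partial\Omega}u^2\,d\mathcal H^{n-1}}{\int_\Omega u^2\,dx},\qquad \beta>0 .
\end{equation}
In 1977 M. Bareket \cite{Ba} conjectured, for planar domains, that the inequality is then reversed:
\begin{equation}\label{bareket}
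\lambda_\beta(\Omega)\le\lambda_\beta(\Omega^*),
\end{equation}
where $\Omega^*$ is a ball with $|\Omega^*|=|\Omega|$.

V. Ferone, C. Nitsch and C. Trombetti \cite{FNT1} proved \eqref{bareket} for domains close to a ball, the closeness depending on $\beta$. P. Freitas and D. Krej\v{c}i\v{r}\'{\i}k \cite{FK} proved it in the plane for small $\beta$. They also found that spherical shells violate it for large $\beta$ in every dimension $n\ge2$. The planar threshold is studied in the recent preprint \cite{Th}. For $n\ge3$ there are even counterexamples diffeomorphic to a ball \cite{FNT2}.

If the surface area is prescribed instead of the volume, the ball is optimal for all $\beta$. This was shown in \cite{AFK} for planar domains, in \cite{BFNT} for convex domains (see also \cite{V}), and recently by L. Zhao \cite{Z} for all Lipschitz sets. Since $\lambda_\beta$ of a ball increases with the radius \cite{AFK}, these results are weaker than \eqref{bareket}.

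P. Antunes, P. Freitas and D. Krej\v{c}i\v{r}\'{\i}k \cite{AFK} conjectured that \eqref{bareket} holds for all $\beta$ when $\Omega$ is convex. For $n\ge3$ this is Open Problem 2 of \cite{BFNT}. Both ends of the range of $\beta$ have been treated. K. Pankrashkin and N. Popoff \cite{PP} obtained \eqref{bareket} for smooth star-shaped domains when $\beta$ exceeds a threshold depending on the domain. N. Gavitone, D. Krej\v{c}i\v{r}\'{\i}k and G. Paoli \cite{GKP} obtained it for convex domains when $\beta$ is below a threshold depending on the volume and the dimension.

\medskip

Here we prove the conjecture in $\R^3$ for all $\beta>0$ and identify the case of equality, see Theorem \ref{main}. Our construction resembles the method used by H. Kova\v{r}\'{\i}k and A. Laptev \cite{KL} for Hardy inequalities with Robin conditions. They split a convex domain into segments normal to the boundary and apply a one-dimensional inequality on each segment, with the distance to the boundary shifted by an amount given by the Robin coefficient. In our setting the shift is an unknown. Each supporting plane receives its own shift, and the shifts are chosen by a variational problem.

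Section \ref{sect-prelim} collects facts about the ball and about convex bodies. The main theorem is stated and proved in Section \ref{sect-convex}.

\section{Preliminaries}\label{sect-prelim}

Let $B$ be the unit ball in $\R^3$. Since $\lambda_\beta(r\Omega)=r^{-2}\lambda_{r\beta}(\Omega)$, we may assume in the proofs that $|\Omega|=|B|$. We write $S=\mathcal H^2/4\pi$ for the normalised area, and $d\omega$ for its restriction to the unit sphere $\Sp$. By the isoperimetric inequality $S(\partial\Omega)\ge1$, with equality only for a ball.

\subsection{The ball}
Define $k>0$ by $k\coth k-1=\beta$ and put
$$
U(t)=\frac{\sinh kt}{kt},\qquad m=\frac{U'}{U},\qquad w=U^2-1=\sum_{j\ge1}c_jt^{2j},\qquad c_j=\frac{2^{2j+1}k^{2j}}{(2j+2)!}.
$$
Then $m(1)=\beta$, the function $U(|x|)$ is the ground state of $B$, and $\lambda_\beta(B)=-k^2$. Moreover,
\begin{equation}\label{riccati}
m'=k^2-m^2-\frac{2m}{t}=\frac{1-U^{-2}}{t^2}>0 .
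\end{equation}
We shall use $c_1=k^2/3$ and the notation
$$
M=U(1)^2,\qquad N=M-1-k^2=\sum_{j\ge2}c_j-2c_1,\qquad
L(\tau)=\int_0^\tau\frac{w(t)}{t^2}\,dt=\sum_{j\ge1}\frac{c_j\tau^{2j-1}}{2j-1}.
$$
The quotient $N/k^2$ increases with $k$. It is negative at $k=11/4$, where $\sinh^2k<64<k^2+k^4$. As $\beta>k-1$, we get
\begin{equation}\label{betalarge}
N>0\quad\Longrightarrow\quad\beta>7/4 .
\end{equation}

All our test functions have the profile
$$
f(t)=\begin{cases}1,&t\le0,\\ U(t),&0\le t\le1,\\ U(1)\,e^{\beta(t-1)},&t\ge1.\end{cases}
$$
The function $g=f'^2+k^2f^2-k^2$ is continuous, non-decreasing and zero for $t\le0$. On $(0,1]$ we have
$$
g(t)=t^{-2}(t^2UU')'-k^2=\sum_{j\ge2}j(2j+1)\,c_j\,t^{2j-2}.
$$
Integration by parts gives, for $0<\tau\le1$, $a\in\R$ and $\varrho=\tau+a$,
\begin{equation}\label{cone}
\int_0^\tau g(t)(t+a)^2\,dt=\varrho^2\,UU'(\tau)+\frac{a\varrho}{\tau}\,w(\tau)+a^2L(\tau)-k^2\Big(\frac{\tau^3}{3}+a\tau\varrho\Big).
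\end{equation}

Let
$$
\Q[u]=\frac1{4\pi}\int_\Omega\big(|\nabla u|^2+k^2u^2\big)\,dx-\beta\int_{\partial\Omega}u^2\,dS .
$$
If $\Q[u]<0$ for some $u\in H^1(\Omega)$, then $\lambda_\beta(\Omega)<\lambda_\beta(B)$. Suppose that $\phi$ is Lipschitz with $|\nabla\phi|=1$ almost everywhere, and put $A(t)=S(\{\phi=t\}\cap\Omega)$. By the coarea formula, $\int_\R A\,dt=1/3$ and
\begin{equation}\label{coarea}
\Q[f(\phi)]=\int_0^\infty g(t)A(t)\,dt+\frac{k^2}{3}-\beta\int_{\partial\Omega}f(\phi)^2\,dS .
\end{equation}

\subsection{Convex bodies}
Let $K\subset\R^3$ be compact and convex with non-empty interior, and let $h_K$ be its support function. We need the following classical facts, see \cite{Sch}. Surface area is monotone under inclusion of convex bodies. Steiner's formula and Minkowski's inequality give
\begin{equation}\label{mink}
S\big(\partial(K+s\overline B)\big)^{1/2}\ge S(\partial K)^{1/2}+s,\qquad s\ge0 .
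\end{equation}
If the centroid of $K$ is at the origin, then
\begin{equation}\label{santalo}
h_K(\omega)\ge\frac{h_K(\omega)+h_K(-\omega)}{4},\qquad\quad
\int_{\Sp}h_K^{-3}\,d\omega\le\frac{|B|}{|K|}.
\end{equation}
The last estimate is the Blaschke--Santal\'o inequality.

\section{Convex domains}\label{sect-convex}

\subsection{The isoperimetric inequality}

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a bounded convex domain and let $\Omega^*$ be a ball of the same volume. Then
$$
\lambda_\beta(\Omega)\le\lambda_\beta(\Omega^*)\qquad\text{for all }\beta>0 .
$$
If equality holds for some $\beta>0$, then $\Omega$ is a ball.
\end{theorem}

\noindent The proof follows Lemma \ref{lem-rays}.

\begin{remark}
No smoothness of $\partial\Omega$ is assumed. By \cite{FK,FNT2}, convexity can be neither dropped nor replaced by a topological condition. Our one-dimensional estimates use the explicit form of $U$, and we make no claim about other dimensions.
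\end{remark}

The theorem also solves, in the convex class, the extremal problem for the trace embedding $H^1(\Omega)\hookrightarrow L^2(\partial\Omega)$, which was treated near the ball in \cite{FNT1}.

\begin{corollary}
Let $\Omega\subset\R^3$ be a convex domain of volume $4\pi R^3/3$. Then
$$
\min_{u\in H^1(\Omega)\setminus H^1_0(\Omega)}\frac{\int_\Omega(|\nabla u|^2+u^2)\,dx}{\int_{\partial\Omega}u^2\,d\mathcal H^2}\le\coth R-\frac1R ,
$$
with equality if and only if $\Omega$ is a ball.
\end{corollary}

\begin{proof}
For $\beta=\coth R-1/R$ we have $\lambda_\beta(\Omega^*)=-1$, which gives equality for the ball. For any other $\Omega$ we have $\lambda_\beta(\Omega)<-1$, and the ground state of $\Omega$ makes the quotient smaller than $\beta$.
\end{proof}

When $N\le0$, a function of the distance to the boundary is a good enough test function. This is the method of parallel coordinates of \cite{PW}, as used in \cite{FK,BFNT,V,GKP}. For large $\beta$ the ground state concentrates where the boundary is most curved \cite{PP}, and a test function should be larger there. We achieve this with a shifted distance function. Its energy is estimated ray by ray, and the volume constraint enters through \eqref{santalo}, applied to its sublevel sets. We begin with the estimates on a single ray.

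\subsection{One-dimensional estimates}

\begin{lemma}\label{lem-q}
For $0<\tau\le1$ put $\varrho=1/\tau$, $a=\varrho-\tau$ and
$$
q(\tau)=\int_0^\tau g(t)(t+a)^2\,dt+\frac{k^2}{3}-\beta f(\tau)^2\varrho^2 .
$$
Then $q(1)=0$, and $q(\tau)<\frac N3(1-\tau^3)$ for $\tau<1$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{cone}. Let $\tau<1$. Since $1-U^{-2}$ is increasing, \eqref{riccati} gives
$$
U(\tau)^2\big(\beta-m(\tau)\big)\ge w(\tau)\,(1/\tau-1).
$$
Inserting this into \eqref{cone} we find
$$
q(\tau)\le w(\tau)(\varrho^2-\varrho)+a^2L(\tau)-c_1(\tau^3+3a-1)
=c_1\Big(2-\frac2\tau\Big)+\sum_{j\ge2}c_jT_j ,
$$
where
$$
T_j=\tau^{2j-2}(1-\tau)+\frac{\tau^{2j-3}(1-\tau^2)^2}{2j-1}.
$$
Put $Y=(1-\tau^3)/3$. Then
\begin{align*}
2-\frac2\tau+2Y&=-\frac23(1-\tau)^2\Big(\frac3\tau+2+\tau\Big)\le-4(1-\tau)^2,\\
T_2-Y&=\frac13(1-\tau)^2(\tau^3+2\tau^2-\tau-1)\le\frac13(1-\tau)^2 .
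\end{align*}
For $j\ge3$ we have $T_j\le\tau^2T_2$, and therefore
$$
T_j-Y\le\tau^2(T_2-Y)-(1-\tau^2)Y\le-\tfrac13(1-\tau)^2 .
$$
Since $N=\sum_{j\ge2}c_j-2c_1$, it follows that
$$
q(\tau)-NY\le-(1-\tau)^2\Big(4c_1-\frac{c_2}3+\frac{c_3}3\Big)
=-(1-\tau)^2\,\frac{k^2}{3}\Big(4-\frac{2k^2}{45}+\frac{k^4}{315}\Big)<0 .\qedhere
$$
\end{proof}

From here until the proof of Theorem \ref{main} we assume that $N>0$. The series
$$
W_0(t)=\frac23\sum_{j\ge2}(2j+1)\,c_j\,t^{2j-2}
$$
is increasing for $t\ge 0$, with $W_0(0)=0$ and $W_0(1)>N$. Define $t_*\in(0,1)$ by $W_0(t_*)=N$, and put $W=\min\{W_0,N\}$ on $[0,\infty)$. For $t<t_*$ we have
$$
g-W=\sum_{j\ge2}(2j+1)\big(j-\tfrac23\big)c_j\,t^{2j-2}.
$$
Comparing coefficients for $t<t_*$, and using the monotonicity of $g$ for $t>t_*$, we obtain
\begin{equation}\label{W}
0\le tW'(t)\le\frac43\big(g(t)-W(t)\big),\qquad t>0,\ t\ne t_* .
\end{equation}
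For $\tau\ge t_*$ let
$$
\varrho(\tau)=\begin{cases}1/\tau,&t_*\le\tau\le1,\\ 2-\tau,&1\le\tau\le3/2,\\ 1/2,&\tau\ge3/2,\end{cases}
\qquad\quad a(\tau)=\varrho(\tau)-\tau .
$$
Finally, set
\begin{align*}
\Phi(t,\tau)&=\max_{0\le z\le(t+a(\tau))_+}\Big[\big(g(t)-W(t)\big)z^2-\frac23W'(t)\,t^{3/2}z^{3/2}\Big],\\
D&=\frac{k^2+N}{3}+\frac13\int_0^{t_*}t^3W'(t)\,dt,\\
\LL(\tau)&=\int_0^\tau\Phi(t,\tau)\,dt+D-\beta f(\tau)^2\varrho(\tau)^2 .
\end{align*}

\begin{lemma}\label{lem-L}
We have $\LL(1)=0$, and $\LL(\tau)<0$ for all other $\tau\ge t_*$.
\end{lemma}

\begin{proof}
We write $\varrho$ and $a$ for $\varrho(\tau)$ and $a(\tau)$. The bracket in the definition of $\Phi$ is a convex function of $z^2$, so its maximum is attained at an endpoint.

\smallskip
\emph{Case $t_*\le\tau\le1$.} Here $a\ge0$. By \eqref{W} the bracket is non-negative at $z=t+a$, so this point is a maximiser. Integrating $W(t)(t+a)^2$ by parts and using $\int_0^{t_*}W'=N$, we get
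$$
\LL(\tau)=q(\tau)-\frac13\int_0^{t_*}W'(t)\Big[\varrho^3-1-\big((t+a)^{3/2}-t^{3/2}\big)^2\Big]dt .
$$
The expression in square brackets is non-increasing in $t$. At $t=\tau$ it equals $1-\tau^3$, because $\varrho\tau=1$. Thus $\LL(1)=0$ and $\LL(\tau)\le q(\tau)-\frac N3(1-\tau^3)$, and Lemma \ref{lem-q} applies.

\smallskip
\emph{Case $1<\tau\le3/2$.} Put $\eta=\tau-1$, so that $a=-2\eta\ge-1$. By convexity, $\frac23t^{3/2}z^{3/2}\ge t^2z-\frac13t^3$ for $z\ge0$. By \eqref{W}, the quadratic polynomial
$$
z\mapsto(g-W)z^2-W'\big(t^2z-\tfrac13t^3\big)
$$
is non-negative on $\R$. Its value at $z=t+a$ therefore dominates the bracket at both endpoints:
$$
\Phi(t,\tau)\le(g-W)(t+a)^2-W'\big(\tfrac23t^3+at^2\big).
$$
We integrate this over $(0,1)$. From \eqref{cone},
$$
\int_0^1g\,(t+a)^2dt=\beta M(1+a)^2+Na+Ca^2-\frac{k^2}{3},\qquad C:=N+L(1).
$$
Dropping the non-negative term $a^2\int_0^1W$, we also have
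$$
\int_0^1\Big[W(t+a)^2+W'\big(\tfrac23t^3+at^2\big)\Big]dt\ge\frac N3+\frac13\int_0^{t_*}t^3W'\,dt+Na .
$$
For $1<t<\tau$ we have $\Phi=(g-N)z^2$ with $z=t+a\ge0$. Consequently
\begin{equation}\label{left}
\LL(\tau)\le Ca^2+\int_1^\tau\Big[(g-N)z^2-\beta\,(f^2z^2)'\Big]dt .
\end{equation}

We claim that $C\le\beta M/3$. Indeed, $\beta M=\sum_{j\ge1}jc_j$, and so
$$
\frac{\beta M}{3}-C=3c_1+\sum_{j\ge1}\Big(\frac j3-\frac{2j}{2j-1}\Big)c_j
\ge\frac43c_1-\frac23c_2-\frac15c_3+\frac4{21}c_4+\frac59c_5 .
$$
With $y=k^2/15$, the right-hand side divided by $\frac43c_1$ equals
$$
1-y-\frac9{28}y^2+\frac{10}{49}y^3+\frac{375}{1386}y^4\ \ge\ 1-y-\frac{y^2}3+\frac{y^3}5+\frac{y^4}4 .
$$
Since $y^3\ge3y-2$ and $y^4\ge2y^2-1$, this is at least $\frac7{20}-\frac25y+\frac16y^2>0$. The claim follows.

To estimate the integral in \eqref{left}, put $s=t-1$ and $E=e^{2\beta s}$. By \eqref{riccati}, $M(k^2-\beta^2-2\beta)=M-1$. Hence the integrand equals
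$$
-2\beta MEz(1-z)+(M-1)(E-1)z^2\ \le\ -2\beta MEz\,(1-z-sz),
$$
where we used $E-1\le2\beta sE$. Substitute $s=\eta u$ with $0\le u\le1$. Then
$$
z=1-\eta(2-u)\ge0,\qquad 1-z-sz=\eta\big(2(1-u)+\eta u(2-u)\big)\ge0 ,
$$
and $E\ge1+\frac72\eta u+6\eta^2u^2$ by \eqref{betalarge}. So the integral in \eqref{left} is at most $-2\beta M\eta^2P(\eta)$, where
\begin{align*}
P(\eta)&=\int_0^1\big(1+\tfrac72\eta u+6\eta^2u^2\big)\big(1-\eta(2-u)\big)\big(2(1-u)+\eta u(2-u)\big)\,du\\
&=1+\frac\eta6-\frac5{24}\eta^2-\frac{22}{15}\eta^3-\frac{11}5\eta^4 .
\end{align*}
This polynomial is concave on $[0,1/2]$, with $P(0)=1$ and $P(1/2)=341/480$. Thus $P>2/3$ there, and $\LL(\tau)\le\beta M\eta^2\big(\frac43-2P(\eta)\big)<0$.

\smallskip
\emph{Case $\tau\ge3/2$.} Now $\Phi(t,\tau)=0$ for $t<\tau-1/2$. On $(\tau-1/2,\tau)$ we have $W'=0$ and $g-W=(\beta^2+k^2)f^2-(M-1)$. Hence
$$
\LL(\tau)=D-\frac{M-1}{24}+D_1e^{2\beta\tau}
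$$
with a constant $D_1$. Since $D\ge(M-1)/3$ and $\LL(3/2)<0$, we have $D_1<0$. Therefore $\LL(\tau)\le\LL(3/2)<0$.
\end{proof}

The next estimate will control the flat parts of the boundary.

\begin{lemma}\label{lem-F}
For every $t_0\in[0,t_*]$,
$$
F(t_0):=\int_{t_0}^{t_*}\Big(g(t)-W(t)-\frac{t-t_0}{6}\,W'(t)\Big)dt-\beta f(t_*)^2<0 .
$$
\end{lemma}

\begin{proof}
Put $\xi=t_0/t_*$. Termwise integration shows that the integral equals $\sum_{j\ge2}b_jc_jt_*^{2j-1}$, where
$$
b_j=\frac{p+2}{9}\Big(\frac\gamma p-1+\xi-\frac\gamma p\,\xi^p\Big),\qquad p=2j-1,\quad\gamma=\frac{9p-1}{2}.
$$
We have $\big(1+\frac3{p-1}\big)^{p-1}\le\gamma$. For $p=3$ this reads $25/4\le13$, and for $p\ge5$ it follows from $e^3<22$. Hence
$$
\xi-\frac\gamma p\,\xi^p\le\frac{p-1}{p}\,\gamma^{-1/(p-1)}\le\frac{(p-1)^2}{p(p+2)},
$$
which gives $b_j\le(p+1)/2=j$. The integral is thus smaller than
$$
\sum_{j\ge1}jc_jt_*^{2j-1}=m(t_*)U(t_*)^2\le\beta f(t_*)^2 .\qedhere
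$$
\end{proof}

\subsection{Shifted distance functions}
For $\chi\in C(\Sp)$ let
\begin{equation}\label{phi}
\phi(x)=\max_{\omega\in\Sp}\big(x\cdot\omega-\chi(\omega)\big),\qquad x\in\R^3 .
\end{equation}
This function is convex and $1$-Lipschitz, tends to infinity at infinity, and satisfies $|\nabla\phi|=1$ almost everywhere. If $\chi=h_\Omega$, then $-\phi$ is the distance to $\partial\Omega$ inside $\Omega$. In general, the distance to the supporting plane with normal $\omega$ is shifted by $\chi(\omega)-h_\Omega(\omega)$.

The shifts are chosen as follows. The argument is a variant of Kantorovich duality, in the spirit of the variational solutions of the Minkowski problem \cite{Sch} and of the moment measure problem \cite{CK}.

\begin{lemma}\label{lem-shift}
There exist $\chi\in C(\Sp)$ with $\chi\le h_\Omega-t_*$ and a probability measure $\pi_0$ on $\partial\Omega\times\Sp$ with the following properties.
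\begin{enumerate}
\item[(i)] $\phi\ge t_*$ on $\partial\Omega$, and $\phi(y)=y\cdot\omega-\chi(\omega)$ for $\pi_0$-almost all $(y,\omega)$.
\item[(ii)] The marginals of $\pi_0$ are $d\mu=\kappa\,dS$ and $d\omega$, where
$$
\kappa\,\varrho(\phi)^2=1-\varepsilon,\qquad 0\le\varepsilon\le1,\qquad\varepsilon=0\ \text{ on }\{\phi>t_*\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma(t)=0$ for $t\le t_*$ and $\Gamma(t)=\int_{t_*}^t\varrho(\tau)^{-2}d\tau$ for $t\ge t_*$. This function is convex and non-decreasing. We minimise
$$
I(\chi)=\int_{\partial\Omega}\Gamma(\phi)\,dS+\int_{\Sp}\chi\,d\omega
$$
over $C(\Sp)$. Replacing $\chi$ by $\max_{y\in\partial\Omega}(y\cdot\omega-\phi(y))$ does not increase $I$. So we may restrict ourselves to functions with Lipschitz constant $R_0=\max_{\overline\Omega}|x|$. If such a function has mean value $c$, then $\phi\ge-c-3R_0$ on $\partial\Omega$. Since $S(\partial\Omega)\ge1$ and $\Gamma(t)\ge4(t-3/2)_+$, we get
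$$
I(\chi)\ge c+4\,(-c-3R_0-3/2)_+ .
$$
Thus minimising sequences are bounded, and a minimiser exists by the Arzel\`a--Ascoli theorem.

Replacing $\chi$ by $\min\{\chi,h_\Omega-t_*\}$ changes $\phi$ into $\max\{\phi,t_*\}$ on $\partial\Omega$, which leaves $\Gamma(\phi)$ unchanged. We may therefore assume that $\chi\le h_\Omega-t_*$ and $\phi\ge t_*$ on $\partial\Omega$.

Put $\psi_0(y,\omega)=y\cdot\omega-\chi(\omega)$, and for $\psi\in C(\partial\Omega\times\Sp)$ let
$$
\Lambda(\psi)=\int_{\partial\Omega}\Big[\Gamma\big(\max_\omega(\psi_0+\psi)(y,\omega)\big)-\Gamma(\phi(y))\Big]dS(y).
$$
This functional is convex. By minimality, $\int\psi\,d\omega\le\Lambda(\psi)$ whenever $\psi$ depends on $\omega$ only. The Hahn--Banach theorem extends $\psi\mapsto\int\psi\,d\omega$ to a linear functional $\pi_0\le\Lambda$ on $C(\partial\Omega\times\Sp)$. Since $\Lambda(\psi)\le0$ for $\psi\le0$, this functional is a positive measure, and its second marginal is $d\omega$.

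The choice $\psi=\phi-\psi_0\ge0$ gives $\int\psi\,d\pi_0\le\Lambda(\psi)=0$, which proves (i). Now take $\psi=\pm s\zeta(y)$ with $0\le\zeta\in C(\partial\Omega)$ and let $s\downarrow0$. This shows that the first marginal lies between $\Gamma'_-(\phi)\,dS$ and $\Gamma'_+(\phi)\,dS$, which is (ii).
\end{proof}

We fix these $\chi,\phi,\mu,\kappa,\varepsilon$ and put
$$
K_t=\{\phi\le t\},\qquad A(t)=S(\{\phi=t\}\cap\Omega),\qquad t_0=\min\big\{t_*,\ (\min_{\R^3}\phi)_+\big\}.
$$
The proof of \eqref{geo} below refines the derivation of the affine isoperimetric inequality from H\"older's inequality and \eqref{santalo}, see \cite{Lu,Sch}. We keep a term which accounts for the flat part of the boundary.

\begin{lemma}\label{lem-rays}
For every $t>0$ with $t\ne\min\phi$ there are measurable functions $Z,R\ge0$ on $\partial\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] $A(t)=\int Z^2\,d\mu+\int R\,dS$.
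\item[(ii)] $Z\le(t+a(\phi))_+$, and $Z=0$ on $\{\phi\le t\}$.
\item[(iii)] $R\le\varepsilon$, and $R=0$ unless $t_0<t<t_*$.
\item[(iv)] If $t<t_*$, then
\end{enumerate}
\begin{equation}\label{geo}
\frac23\,t^{3/2}\int Z^{3/2}\,d\mu+\frac{(t-t_0)_+}{6}\int R\,dS\ \le\ \frac{1+t^3}{3}-\int_t^\infty A(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
If $t<\min\phi$, take $Z=R=0$. Let $t>\min\phi$, so that $K_t$ is a convex body with boundary $\{\phi=t\}$. Denote by $p$ the nearest point projection onto $K_t$. Outside $K_t$ put $\mathbf n(y)=(y-p(y))/|y-p(y)|$. The map $p$ is Lipschitz and $\mathbf n$ is locally Lipschitz. Let
$$
\Sigma=\big\{y\in\partial\Omega:\ p(y)\in\Omega,\ \ \phi(y)-t=|y-p(y)|>0\big\},
$$
and write $s=\phi(y)-t$ for $y\in\Sigma$.

\smallskip
\emph{Rays.} Let $x\in\partial K_t\cap\Omega$ and let $\omega$ be a maximiser in \eqref{phi} at $x$. Then $\omega$ is an outer normal of $K_t$ at $x$, and $\phi(x+r\omega)=t+r$ for $r\ge0$. This ray leaves $\Omega$ at a point $y\in\Sigma$ with $p(y)=x$. Thus $p$ maps $\Sigma$ onto $\partial K_t\cap\Omega$. A point at which $K_t$ has a unique normal has only one preimage, and almost all points are of this kind. Let $\Theta$ be the tangential Jacobian of $p|_{\partial\Omega}$ on $\Sigma$, extended by zero. By the area formula,
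\begin{equation}\label{area}
\int_{\partial K_t\cap\Omega}\zeta\,dS=\int_\Sigma\zeta(p(y))\,\Theta(y)\,dS(y)
\end{equation}
for bounded Borel functions $\zeta$.

If $y\in\Sigma$ and $\omega$ is a maximiser in \eqref{phi} at $y$, then $s\le(y-p(y))\cdot\omega$. This forces $\omega=\mathbf n(y)$. By Lemma \ref{lem-shift} we conclude that
\begin{equation}\label{push}
\text{the image of $\mu|_\Sigma$ under $\mathbf n$ is at most $d\omega$.}
\end{equation}
Let $\Theta_1$ be the tangential Jacobian of $\mathbf n|_{\partial\Omega}$. For compact $G\subset\Sigma$ we get $\mu(G)\le S(\mathbf n(G))\le\int_G\Theta_1\,dS$. Hence $\kappa\le\Theta_1$ almost everywhere on $\Sigma$.

\smallskip
\emph{Jacobians.} At almost every $y\in\Sigma$ the surface $\partial\Omega$ has a tangent plane $T$ and $p|_{\partial\Omega}$ is differentiable. Since $p(y)\in\Omega$, the vector $\mathbf n(y)$ is transversal to $T$. For $x$ near $y$, the line through $x$ with direction $\mathbf n(x)$ meets $\partial\Omega$ at a point $x'=y+\Pi(x-y)+o(|x-y|)$, where $\Pi$ projects onto $T$ along $\mathbf n(y)$. As $p(x)=p(x')$, the map $p$ is differentiable at $y$ as a map on $\R^3$.

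Both $p(x)$ and $x-p(x)$ are gradients of convex functions. Therefore $Dp(y)$ is symmetric, vanishes on $\mathbf n(y)$, and has eigenvalues $\alpha_1,\alpha_2\in[0,1]$ on $\mathbf n(y)^\perp$. The derivative $D\mathbf n(y)$ also vanishes on $\mathbf n(y)$, and it equals $(\mathrm{Id}-Dp(y))/s$ on $\mathbf n(y)^\perp$. Hence $\Theta\le\alpha_1\alpha_2$ and $s^2\Theta_1\le(1-\alpha_1)(1-\alpha_2)$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{growth}
\sqrt\Theta+s\sqrt\kappa\le1\qquad\text{almost everywhere on }\Sigma .
\end{equation}

\smallskip
\emph{Proof of {\rm(i)--(iii)}.} Write $\varrho=\varrho(\phi(y))$, so that $\varrho-s=t+a(\phi(y))$. Where $\varepsilon=0$, inequality \eqref{growth} gives $\Theta\le\kappa(\varrho-s)_+^2$. Where $\varepsilon>0$, we have $\phi=t_*$, $s<t_*<\varrho$ and $\sqrt\kappa\ge\kappa\varrho$, so that
$$
\Theta\le1-2s\sqrt\kappa+s^2\kappa\le\kappa(\varrho-s)^2+\varepsilon .
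$$
On $\Sigma\cap\{\kappa>0\}$ define $Z\ge0$ by $\kappa Z^2=\min\{\Theta,\kappa(\varrho-s)_+^2\}$, and put $Z=0$ elsewhere. Let $R=\Theta-\kappa Z^2$. After a modification on a null set, (i)--(iii) follow from these bounds and \eqref{area}.

\smallskip
\emph{Proof of {\rm(iv)}.} Let $t<t_*$. Since $\chi\le h_\Omega-t_*$, we have $K_t\subset\Omega$. Hence
$$
v:=\frac{|K_t|}{|B|}=1-3\int_t^\infty A(s)\,ds .
$$
Let $h$ be the support function of $K_t$ with respect to its centroid. Since $\phi$ is $1$-Lipschitz, $K_t$ contains a ball of radius $t-\min\phi\ge t-t_0$. So $h\ge(t-t_0)/2$ by \eqref{santalo}. The divergence theorem on $K_t$ and \eqref{area} give $v=\int_\Sigma h(\mathbf n)\,\Theta\,dS$, and therefore
$$
X:=\int_\Sigma h(\mathbf n)Z^2\,d\mu\ \le\ v-\frac{t-t_0}{2}\int R\,dS .
$$
By H\"older's inequality, \eqref{push}, \eqref{santalo} and $X\le v$,
$$
\int Z^{3/2}\,d\mu\le X^{3/4}\Big(\int_{\Sp}h^{-3}d\omega\Big)^{1/4}\le X^{3/4}v^{-1/4}\le X^{1/2}.
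$$
Since $\frac23t^{3/2}X^{1/2}\le\frac13(t^3+X)$, we obtain \eqref{geo}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $|\Omega|=|B|$ and suppose that $\Omega$ is not a ball, so that $S(\partial\Omega)>1$. It is enough to find $u$ with $\Q[u]<0$.

Assume first that $N\le0$. Put
$$
\varrho=S(\partial\Omega)^{1/2},\qquad\tau=1/\varrho<1,\qquad\phi(x)=\tau-\dist(x,\partial\Omega).
$$
For $t<\tau$ let $K=\{x\in\Omega:\phi(x)\le t\}$. This set is convex and $K+(\tau-t)\overline B\subset\overline\Omega$. By \eqref{mink}, $A(t)\le(\varrho-\tau+t)^2$ for almost every $t\in(0,\tau)$. Hence \eqref{coarea} and Lemma \ref{lem-q} give
$$
\Q[f(\phi)]\le q(\tau)<\frac N3(1-\tau^3)\le0 .
$$

Now assume that $N>0$, and take $\phi$ from Lemma \ref{lem-shift}. For almost every $t>0$, parts (i) and (iv) of Lemma \ref{lem-rays} give
\begin{align*}
&(g-W)A(t)-W'(t)\Big(\frac{1+t^3}{3}-\int_t^\infty A(s)\,ds\Big)\\
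&\quad\le\int\Big[(g-W)Z^2-\frac23W't^{3/2}Z^{3/2}\Big]d\mu+\Big(g-W-\frac{(t-t_0)_+}{6}W'\Big)\int R\,dS .
\end{align*}
Here we used that $W'(t)=0$ for $t>t_*$. The coefficient of the last integral is non-negative by \eqref{W}. By parts (ii) and (iii), the right-hand side is at most
$$
\int_{\{\phi>t\}}\Phi(t,\phi)\,d\mu+\mathbf 1_{(t_0,t_*)}(t)\Big(g-W-\frac{t-t_0}{6}W'\Big)\int\varepsilon\,dS .
$$
We integrate over $t>0$. By Fubini's theorem,
$$
\int_0^\infty W'(t)\int_t^\infty A(s)\,ds\,dt=\int_0^\infty WA\,dt,
$$
so the integral of the left-hand side is $\int_0^\infty gA\,dt+k^2/3-D$. Moreover, $dS=\varrho(\phi)^2d\mu+\varepsilon\,dS$ on $\partial\Omega$, and $\phi=t_*$ wherever $\varepsilon>0$. Since $\mu$ is a probability measure, \eqref{coarea} now yields
$$
\Q[f(\phi)]\le\int_{\partial\Omega}\LL(\phi)\,d\mu+F(t_0)\int_{\partial\Omega}\varepsilon\,dS .
$$
Both terms are non-positive by Lemmas \ref{lem-L} and \ref{lem-F}. If both vanished, then $\phi=1$ would hold $\mu$-almost everywhere and $\varepsilon=0$ would hold $S$-almost everywhere. This would give $S(\partial\Omega)=\int\varrho(\phi)^2d\mu=1$, a contradiction. Hence $\Q[f(\phi)]<0$.
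\end{proof}

\end{document}
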